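\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
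\newcommand{\del}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tGP}{\widetilde{\mathsf{GP}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\title{Exact Decoupling of the NLS Hierarchy into Two KdV Hierarchies\\ and Long-wave Approximation for All Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a nonlinear change of variables which, near a constant nonzero background, conjugates the defocusing NLS hierarchy to two uncoupled copies of the KdV hierarchy. Each odd flow becomes a pair of ordinary KdV flows. Each even flow, including the Gross--Pitaevskii equation, becomes a pair of explicit resummations of the KdV hierarchy. In the long-wave regime we prove that the change of variables stays $O(\eps^2)$-close to the identity, up to signs, along the entire orbit. This gives a long-wave approximation with error $O(\eps^2)$ uniformly for all time, for localized profiles of arbitrary size. Truncating the resummed flow after the $n$-th KdV flow describes Gross--Pitaevskii long waves for times $o(\eps^{-2n-3})$, for every $n$.
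\end{abstract}

\tableofcontents

\section{Introduction}

Let $N\ge2$. We study the first $N$ flows $\del_{t_n}q=\mathcal X_n(q)$ of the defocusing NLS hierarchy, whose vector fields begin with
\[
\mathcal X_0=-iq,\qquad \mathcal X_1=q_x,\qquad \mathcal X_2=i(q_{xx}-2|q|^2q),\qquad \mathcal X_3=-q_{xxx}+6|q|^2q_x,
\]
under the boundary condition $|q|\to1$ as $|x|\to\infty$. Following R.~Wegner \cite{W}, we change the time variables linearly and work with
\begin{equation}\tag{$\tGP_n$}\label{GPn}
\del_{t_n}q=\widetilde{\mathcal X}_n(q),\qquad\text{where}\quad
\mathcal X_{2k-j}=\sum_{m=0}^k\binom{k-\frac12}{k-m}4^{k-m}\widetilde{\mathcal X}_{2m-j}\quad(j=0,1)
\end{equation}
and $\widetilde{\mathcal X}_{-1}=0$. Then $(\tGP_2)$ is the Gross--Pitaevskii equation $iq_t+q_{xx}=2(|q|^2-1)q$, and $(\tGP_3)$ is the complex mKdV equation $q_t+q_{xxx}=6(|q|^2-1)q_x$.

Our solutions do not vanish, and we describe them by $w=(w_+,w_-)$, where
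\[
a=|q|,\qquad v=\Imag\frac{q_x}{q},\qquad w_\pm=\frac v2\pm(a-1).
\]
The flow $n=0$ does not move $w$ and is omitted. For $\eps\in(0,1]$ the long-wave variables are
\begin{equation}\label{scaling}
\begin{gathered}
w(x)=\eps^2W(X),\qquad X=\sqrt2\eps x,\\
T_{2m+1}=(\sqrt2\eps)^{2m+1}t_{2m+1},\qquad T_{2m+2}=2(\sqrt2\eps)^{2m+1}t_{2m+2},
\end{gathered}
\end{equation}
and we write $\bT=(T_1,\dots,T_N)$.

Our main results are Theorems \ref{thm:1} and \ref{thm:2}. The first says that in suitable coordinates the waves $W_+$ and $W_-$ do not interact, and that each is governed exactly by the KdV hierarchy. The second says that these coordinates differ from $\pm W_\pm$ by $O(\eps^2)$ for all time. Examples \ref{ex:1}--\ref{ex:3} spell out particular cases.

\subsection{From the KdV hierarchy to the resummed flows}

Let $U$ be a real Schwartz function. We use the normalized diagonal Green's function and its asymptotic expansion as $\mu\to\infty$:
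\[
\Gamma(\mu;U)(X)=2\mu\,(-\del_X^2+U+\mu^2)^{-1}(X,X)\sim\sum_{j\ge0}\Gamma_j\mu^{-2j},\qquad
\cR_l(\mu;U)=\Gamma(\mu;U)-\sum_{j=0}^l\Gamma_j\mu^{-2j}.
\]
Here $\Gamma_0=1$, $\Gamma_1=-\frac12U$, $\Gamma_2=\frac18(3U^2-U_{XX}),\dots$ are the Gelfand--Dickey polynomials \cite{GD}. With $\cL=-\frac12\del_X^3+2U\del_X+U_X$ one has
\begin{equation}\label{lenard}
\cL\Gamma=-2\mu^2\del_X\Gamma,\qquad \cL\Gamma_j=-2\del_X\Gamma_{j+1}.
\end{equation}
The vector fields of the KdV hierarchy are $K_j(U)=-2(-4)^j\del_X\Gamma_{j+1}$. Thus $K_0=U_X$ and $K_1=-U_{XXX}+6UU_X$, as in \cite{W}.

If $-\del_X^2+U>-\frac1{2\eps^2}$, we define the \emph{resummed} vector fields
\begin{equation}\label{resummed}
K^\eps_m(U)=K_m(U)+\frac4\pi\int_{\frac1{\sqrt2\eps}}^\infty\mu\,(-4\mu^2)^m\sqrt{2\eps^2\mu^2-1}\;\del_X\cR_{m+1}(\mu;U)\dd\mu .
\end{equation}
The integral converges in every $H^s$ by Lemma \ref{lem:green}. The name refers to the asymptotic expansion
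\begin{equation}\label{expansion}
K_m^\eps\sim\sum_{j\ge0}\omega_jK_{m+j},\qquad \omega_j=\binom{1/2}{j}\Big(\frac{\eps^2}2\Big)^j,
\end{equation}
which we quantify in \eqref{remainder}. The linear part of $K_0^\eps$ has the Bogoliubov symbol $i\xi\sqrt{1+\eps^2\xi^2/2}$. Our effective system consists of two uncoupled hierarchies, one for each sign:
\begin{equation}\label{eff}
\del_{T_{2m+1}}U_\pm=K_m(U_\pm),\qquad \del_{T_{2m+2}}U_\pm=\mp K_m^\eps(U_\pm).
\end{equation}

\subsection{Review of approximation results}

F.~B\'ethuel, P.~Gravejat, J.-C.~Saut, and D.~Smets \cite{BGSS} proved that Gross--Pitaevskii long waves split into two KdV waves, with an error of order $\eps^2e^{C\eps^3|t|}$. This is useful for $|t|\lesssim\eps^{-3}\log\frac1\eps$. Other proofs on the time scale $\eps^{-3}$ are due to D.~Chiron and F.~Rousset \cite{CR} and to G.~Schneider and N.~Thorin \cite{ST}. The authors of \cite{BGSS} asked how the two equations are related at the level of their spectral problems. R.~Wegner \cite{W} matched all conserved quantities up to $O(\eps^2)$, and approximated each flow \eqref{GPn} by its leading KdV flow with an error bound that is exponential in $\bT$. The next order is the subject of a conjecture in \cite[Remark 1.9]{W}. The recent long-time results of H.~Koch and R.~Liu \cite{KL} for the Toda lattice and of Y.~Hong and J.~Jang \cite{HJ} for the Boussinesq equation also extend the natural time scale by a logarithm.

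It has long been expected that the whole KdV hierarchy describes long waves on longer time scales; see the discussion in \cite{W}. Formal evidence comes from the multiple-time expansions of R.~A.~Kraenkel, M.~A.~Manna, and J.~G.~Pereira \cite{KMP}. Normal forms to low finite order are found in \cite{HK,B,GPR}. For integrable equations, V.~E.~Zakharov and E.~A.~Kuznetsov \cite{ZK} expanded the spectral problems formally. D.~Bambusi, T.~Kappeler, and T.~Paul \cite{BKP} showed that two Hill operators describe the spectral edges of the periodic Toda lattice. S.~Hofbauer and G.~Schneider \cite{HS} used inverse scattering to justify a linear Schr\"odinger approximation of solitonless KdV solutions beyond its natural time scale. Apart from stability results near solitary waves, we know of no long-wave approximation that holds uniformly for all time.

\subsection{Exact decoupling of hierarchies}

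Write $\Sch=\Sch(\R;\R)$ and $\I g(x)=\int_x^\infty g$. For $w\in\Sch^2$ set
\[
\theta=\I(w_++w_-),\qquad \tn{w}=\|w\|_{H^2}+\|\theta\|_{L^\infty}.
\]
Up to a sign and a constant, $\theta$ is the phase of $q$. We use the open sets
\[
\D=\{w\in\Sch^2:\tn w<\delta\},\qquad \D'=\{u\in\Sch^2:\|u\|_{H^{k_0}}+\|\I u\|_{L^\infty}<\delta'\}.
\]
A map between such sets is called \emph{smooth} if it sends $C^\infty$ families with finitely many parameters to $C^\infty$ families.

\begin{theorem}[Decoupling of the NLS hierarchy]\label{thm:1}
There exist $\delta,\delta'>0$, $k_0\in\N$, and a smooth injective map
\[
\M:\D\longrightarrow\Sch^2,\qquad w\longmapsto(u_+,u_-),
\]
with $-\del_x^2+u_\pm>-1$ and the following properties.
\begin{enumerate}[(i)]
\item The range of $\M$ contains $\D'$, and $\M^{-1}$ is smooth on $\D'$.
\item Let $w$ be a smooth curve in $\D$ which solves \eqref{GPn} for some $n\ge1$. For any $\eps\in(0,1]$ define $U_\pm$ by $u_\pm(x)=2\eps^2U_\pm(X)$. Then $U_+$ and $U_-$ solve the equations for $\del_{T_n}$ in \eqref{eff} exactly.
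\end{enumerate}
\end{theorem}

The map $\M$ depends neither on $n$ nor on $\eps$, and the theorem is not restricted to long waves. For $n=3$ it turns the complex mKdV equation into two independent real KdV equations. It is thus a counterpart of Miura's map \cite{M}, which applies to real $q$.

\subsection{Quantitative approximation for all time}

We write $\|g\|_{r,p}=\sum_{j\le r}\|\del^jg\|_{L^p}$. The global solutions $W$ below are provided by Proposition \ref{prop:wp}.

\begin{theorem}[Long-wave approximation for all time]\label{thm:2}
For all $N\ge2$ and $s\in\N$ there exists $r\in\N$ such that for every $R>0$ there are $\eps_0,C>0$ with the following properties for $\eps\in(0,\eps_0)$.
\begin{enumerate}[(i)]
\item Let $W$ solve \eqref{GPn} for $1\le n\le N$, with $W(\mathbf 0)\in\Sch^2$ and $\|W(\mathbf 0)\|_{r,1}\le R$. Then $w$ stays in $\D$ for all times. The functions $U_\pm$ from Theorem \ref{thm:1} solve \eqref{eff} on $\R^N$, and
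\begin{equation}\label{main}
\sup_{\bT\in\R^N}\big\|W_\pm(\bT)\mp U_\pm(\bT)\big\|_{H^s}\le C\eps^2 .
\end{equation}
Each $U_\pm$ is the only solution of its equations in $C^\infty(\R^N;\Sch)$ with its initial value.
\item Conversely, for every $U^0\in\Sch^2$ with $\|U^0\|_{r,1}\le R$ there is a solution $W$ for which the conclusions of (i) hold with $U(\mathbf 0)=U^0$.
\end{enumerate}
\end{theorem}

There is no smallness or spectral assumption on the profiles. They may contain solitons, radiation, and threshold resonances. Note that the initial value $U_\pm(\mathbf 0)$ is given by $\M$, so it agrees with $\pm W_\pm(\mathbf 0)$ only up to $O(\eps^2)$. We make no claim about the uncorrected initial value, and we have not tried to minimize $r$.

Truncating \eqref{expansion} justifies the classical KdV hierarchy to all orders.

\begin{corollary}[Approximation by the KdV hierarchy to all orders]\label{cor}
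Let $n\in\N$ and assume the setting of Theorem \ref{thm:2}, with $r,\eps_0,C$ now depending also on $n$. Let $\mathcal U_\pm(\tau_0,\tau_1,\dots)$ solve the KdV hierarchy $\del_{\tau_l}\mathcal U_\pm=K_l(\mathcal U_\pm)$ with initial value $U_\pm(\mathbf 0)$. Put
\[
\tau_l^\pm=T_{2l+1}\mp\sum_{j=0}^{\min\{n,l\}}\omega_jT_{2(l-j)+2},
\]
where $T_j=0$ for $j>N$. Then for all $\bT\in\R^N$
\[
\big\|W_\pm(\bT)\mp\mathcal U_\pm(\tau^\pm)\big\|_{H^s}\le C\Big(\eps^2+\eps^{2n+2}\sum_m|T_{2m+2}|\Big).
\]
\end{corollary}

Let us describe the proof. For small $w$ the imaginary axis separates the spectrum of the Dirac operator into two halves. On this axis the Jost solutions are controlled by conserved Sobolev norms and by $\theta$. We solve a small Riemann--Hilbert problem there, which removes one half of the spectrum and leaves a Schr\"odinger operator. No weighted norm enters, and this is what makes uniformity in time possible. It remains to bound $\theta$. We do so by an isospectral bound for the primitive of a Schr\"odinger potential (Lemma \ref{lem:primitive}).

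Several ideas are borrowed. Deriving a differential equation from uniqueness in a factorization problem is the principle of the dressing method \cite{ZS,SW}. S.~Kotani \cite{Ko} constructed KdV flows from Weyl functions on a contour around the spectrum. The vector fields $\del_X\Gamma(\mu)$, and the comparison of two commuting flows through their difference, are central to the work of R.~Killip and M.~Vi\c san \cite{KV}. The use of the local spectral density together with a trace formula is in the spirit of P.~Deift and R.~Killip \cite{DK}.

\subsection{Examples}

\begin{example}[Complex mKdV]\label{ex:1}
Along $(\tGP_3)$ both $U_\pm$ solve the ordinary KdV equation in the time $T_3$. By \eqref{main} the KdV approximation of this equation has error $O(\eps^2)$ for all $t\in\R$. The same holds for every odd flow and the corresponding flow of the KdV hierarchy.
\end{example}

\begin{example}[Gross--Pitaevskii]\label{ex:2}
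Let $T=2\sqrt2\eps t$. The two scalar equations $\del_TU_\pm=\mp K_0^\eps(U_\pm)$ describe the solution with error $O(\eps^2)$ for all $t\in\R$. The local equations
\[
\del_TU_\pm=\mp\Big(K_0+\frac{\eps^2}4K_1-\frac{\eps^4}{32}K_2+\dots+\omega_nK_n\Big)(U_\pm)
\]
describe it with error $O(\eps^2)$ for $|t|\lesssim\eps^{-2n-1}$, and with error $o(1)$ for $|t|=o(\eps^{-2n-3})$.
\end{example}

\begin{example}[Co-moving frames]\label{ex:3}
Take $T_{2m+2}=T$, $T_{2m+1}=\pm T$, and all other times zero. With $n=1$ the only nonzero KdV time for $W_\pm$ is $\tau^\pm_{m+1}=\mp\eps^2T/4$. So this component follows the next flow $K_{m+1}$ on the scale $|T|\sim\eps^{-2}$. This is the behavior conjectured in \cite[Remark 1.9]{W}, here for every $m$ and with the initial value given by $\M$.
\end{example}

\subsection{Notations and definitions}

We use the matrices $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, and $\J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

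Let $\A$ be the real Wiener algebra on the unit circle $\T$. It consists of the functions $g(\rho)=\sum_{j\in\mathbb Z}g_j\rho^j$ with real $g_j$ and $\|g\|=\sum|g_j|<\infty$. Complex conjugation acts on $\A$ by $\bar g(\rho)=g(1/\rho)$. Every $g\in C^1(\T)$ with $g(\bar\rho)=\overline{g(\rho)}$ lies in $\A$, with $\|g\|\le C\|g\|_{C^1}$. We write $\A_+$ for the subalgebra with $g_j=0$ for $j<0$, $\E$ for the even elements of $\A_+$, and $g^o$ for the odd part of $g$.

To count powers of $\eps$ we attach to $w\in\Sch^2$ the envelopes
\[
e_J(x)=\max_{j\le J}\ \sup_{y\in\R}\ e^{-|x-y|}\eps^{-2-j}|\del^jw(y)| .
\]
They decay rapidly and satisfy $e_J(x+y)\le e^{|y|}e_J(x)$. Since $\sup_ye^{-|x-y|}|g(y)|\le\int e^{-|x-y|}(|g|+|g'|)\dd y$, Young's inequality gives
\begin{equation}\label{envelope}
\|e_J\|_{L^p}\le C_J\,\eps^{-1/p}\|W\|_{J+1,p},\qquad 1\le p\le\infty .
\end{equation}
Let $g$ be a smooth Banach space valued function of $x$ which is constructed from $w$. We write $g=O_k$ if for every $j$ there is a $J$ such that, for all $\eps\in(0,1]$,
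\[
\|\del_x^jg(x)\|\le C\eps^{k+j}e_J(x),
\]
where $C$ depends only on $j$ and an upper bound for $\|e_J\|_{L^\infty}$. Such a $g$ is a Schwartz function. Clearly $w=O_2$, $\del_xO_k=O_{k+1}$, and $O_kO_l=O_{k+l}$. Suppose that $g_x=O_2$ and that $\Theta$ has bounded derivatives of all orders on the range of $g$. By the chain rule $\Theta(g)_x=O_2$, and multiplication by $\Theta(g)$ preserves each $O_k$.

\section{Definition and approximation of the map $\M$}

\subsection{Lax pairs}

Removing the phase of $q$ by a gauge transformation, as in \cite{LP,W}, and conjugating by a constant matrix brings the Zakharov--Shabat problem into the real form
\begin{equation}\label{dirac}
\varphi_x=A\varphi,\qquad A=\Big(\lambda+\frac v2\Big)\J+a\sigma_1=\begin{pmatrix}0&1+\lambda+w_+\\1-\lambda-w_-&0\end{pmatrix}.
\end{equation}
Put $\kappa^2=1-\lambda^2$. The flow \eqref{GPn} has a zero curvature representation
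\begin{equation}\label{zc}
A_t-V_x+[A,V]=0 .
\end{equation}
Here $V$ is a polynomial in $\lambda$ whose coefficients are real traceless matrices, depending smoothly on $w$ and finitely many of its derivatives. At $w=0$ we have
\begin{equation}\label{p}
V=p_n(\lambda)A,\qquad p_{2m+1}=(-4\kappa^2)^m,\qquad p_{2m+2}=2\lambda(-4\kappa^2)^m .
\end{equation}
For instance, $V=(2\lambda-v)A+\frac{a_{xx}}{2a}\J-a_x\sigma_3$ for $n=2$.

These are the standard AKNS formulas \cite[Chapter 3]{GH}; let us check the normalization \eqref{p}. In the original gauge the matrix for $\mathcal X_n$ is the polynomial part of $\frac12(2\lambda)^nQ$, where $Q=-i\sigma_3+O(\lambda^{-1})$ is the formal solution of $Q_x=[A,Q]$, $Q^2=-1$. For constant unimodular $q$ we have $Q=A/z$ with $z=\sqrt{\lambda^2-1}$. So $V$ is $A$ times the polynomial part of $(2\lambda)^n/(2z)$, plus a constant multiple of $\sigma_3$. The latter generates a phase rotation and disappears in the gauge \eqref{dirac}. Now \eqref{p} follows by comparing the definition of $\widetilde{\mathcal X}_n$ with
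\[
\frac{(2\lambda)^{2k-1}}{2z}=\sum_{m\le k}\binom{k-\frac12}{k-m}4^{k-m}(2z)^{2m-2}.
\]

The two halves of the spectrum are exchanged by the involution
\begin{equation}\label{tilde}
\widetilde w=(\widetilde w_+,\widetilde w_-)=(-w_-,-w_+),\qquad A[\widetilde w](\lambda)=\sigma_1A[w](-\lambda)\sigma_1 .
\end{equation}
It preserves $\D$, and it replaces $p_n(\lambda)$ by $p_n(-\lambda)$ in \eqref{p}.

\subsection{Jost solutions on a circle separating the spectrum}

We parametrize the curve $\lambda^2+\kappa^2=1$ by
\[
\lambda=\frac{1-\rho^2}{1+\rho^2},\qquad\kappa=\frac{2\rho}{1+\rho^2},\qquad\text{so that}\quad 1+\lambda=\frac\kappa\rho,\quad 1-\lambda=\kappa\rho .
\]
The disc $|\rho|<1$ covers the half-plane $\Real\lambda>0$ twice, and $\rho=0$ corresponds to $\lambda=1$. Elements of $\E$ are therefore bounded holomorphic functions of $\lambda$ in this half-plane, real on the real axis and continuous up to the boundary. Note that $1,\lambda\in(1+\lambda)\E$. For $\rho\in\T\setminus\{\pm i\}$ the number $\lambda$ is imaginary and $\kappa$ is real with $|\kappa|\ge1$. The function
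\[
\eta=\kappa^{-1}=\tfrac12(\rho+\rho^{-1})
\]
is smooth on all of $\T$. We shall obtain the Jost solutions from the Riccati equation
\begin{equation}\label{riccati}
\eta\nu_x=2\nu+\mathcal N,\qquad \mathcal N=\eta\nu^2+\rho^{-1}w_-+\rho w_+(1+\eta\nu)^2 .
\end{equation}

\begin{lemma}\label{lem:riccati}
If $w\in\Sch^2$ and $\|w\|_{H^2}$ is sufficiently small, then \eqref{riccati} has an $\A$-valued solution $\nu=O_2$, which depends smoothly on $w$. With $\sigma=\nu+\rho w_+(1+\eta\nu)$ and $S=\I\sigma$ we have, for all $x$,
\begin{equation}\label{Sbound}
\|\nu\|+\|\eta\nu_x\|+\|\sigma\|+\big\|S-\bar S-\tfrac12(\rho-\rho^{-1})\theta\big\|\le C\|w\|_{H^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal Pg(x)=\int_0^\infty e^{-2\zeta}g(x+\eta\zeta)\dd\zeta$. For bounded $\nu$, equation \eqref{riccati} is equivalent to $\nu=-\mathcal P\mathcal N$. Since $\|\mathcal P\|_{L^\infty\to L^\infty}\le\frac12$, this is a contraction on a small ball of bounded uniformly continuous functions, uniformly in $\rho\in\T$. The fixed point depends analytically on $w$ and commutes with translations, so all its $x$-derivatives are bounded. Using
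\[
\del_\eta\mathcal Pg(x)=\int_0^\infty\zeta e^{-2\zeta}g_x(x+\eta\zeta)\dd\zeta
\]
and taking difference quotients, we see that these derivatives are $C^1$ in $\vartheta=\arg\rho$. Uniqueness gives $\nu(x,\bar\rho)=\overline{\nu(x,\rho)}$.

Each function $y=\del_x^j\del_\vartheta^i\nu$ with $i\le1$, including $\nu$ itself, satisfies an equation $y=\mathcal P(g_1y)+g_2$ with $|g_1|\le\frac12$. Here $g_2$ involves only $w$, the lower $x$-derivatives of $\del_\vartheta^i\nu$ and, if $i=1$, the $x$-derivatives of $\nu$ up to order $j+1$. We have $e_J(x+\eta\zeta)\le e^\zeta e_J(x)$, and in particular $\mathcal Pe_J\le e_J$. Induction on $j$, first for $i=0$ and then for $i=1$, and a Neumann series give $|y|\le C\eps^{2+j}e_{j+i}$. Hence $\nu=O_2$ in $\A$. If $w$ depends on parameters, we include its parameter derivatives in the envelopes, and the same induction shows that $\nu$ is a smooth family of Schwartz functions.

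Now take $\eps=1$. Then $\|\nu\|\le Ce_1$ and $\|e_1\|_{L^2\cap L^\infty}\le C\|w\|_{H^2}$. Together with \eqref{riccati} this bounds the first three terms in \eqref{Sbound}. Substituting $\nu=\frac12(\eta\nu_x-\mathcal N)$ gives
\begin{equation}\label{sigma}
\big\|\sigma-\tfrac12(\rho w_+-\rho^{-1}w_-)-\tfrac12\eta\nu_x\big\|\le Ce_1^2 .
\end{equation}
We integrate this and subtract the complex conjugate to bound the last term.
\end{proof}

For $\rho\in\T\setminus\{\pm i\}$, substitution shows that
\begin{equation}\label{jost}
\varphi=e^{-\kappa x}\bm,\qquad \bm=e^S\begin{pmatrix}1\\-\rho(1+\eta\nu)\end{pmatrix}
\end{equation}
solves \eqref{dirac}. Replacing $\rho$ by $-\rho$ fixes $\lambda$ and reverses $\kappa$. The matrix $\Phi=(\varphi(\rho)\,|\,\varphi(-\rho))$ has constant determinant, equal to its limit $2\rho$ at $+\infty$, so it is a fundamental matrix. Consequently the solutions of size $O(e^{-\kappa x})$ on all of $\R$ are the multiples of $\varphi$, and $\varphi$ is singled out by $\bm(+\infty)=(1,-\rho)^T$. With \eqref{tilde} this yields
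\begin{equation}\label{mtilde}
\bm[\widetilde w]=-\rho\,\sigma_1\overline{\bm[w]} .
\end{equation}

\subsection{From the Dirac operator to a Schr\"odinger operator}

Let $w\in\D$. We identify a row $\gamma=(\alpha,\beta)\in\E^2$ with the function $F=\alpha-\rho\beta\in\A_+$. By \eqref{jost},
\begin{equation}\label{T}
\gamma\varphi=e^{-\kappa x+\Real S}\,\cT F,\qquad \cT F=e^{(S-\bar S)/2}\,(F+\eta\nu F^o).
\end{equation}
Here $\cT=\cT(x)$ is a bounded operator on $\A$. Lemma \ref{lem:riccati} gives
\begin{equation}\label{Tbound}
\|\cT-1\|+\|\cT_x\|\le C\tn w,\qquad \cT_x=O_2,\qquad \cT(+\infty)=1 .
\end{equation}
We call a row $\gamma\in(1+\lambda)\E^2$ \emph{admissible} at $x$ if $\gamma\varphi(x)$ is real on $\T\setminus\{\pm i\}$. We write $\gamma(1)$ for its value at $\lambda=1$.

\begin{lemma}\label{lem:rh}
For sufficiently small $\delta$ the following hold at every $x$.
\begin{enumerate}[(i)]
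\item There is exactly one admissible row $\gamma^0\in\E^2$ whose first entry is $1$ at $\lambda=1$. It is an analytic function of $\cT$, equal to $(1,0)$ for $\cT=1$.
\item An admissible row $\gamma\in(1+\lambda)\E^2$ with $\gamma(1)=0$ vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $F\mapsto F-\bar F$ is a bijection from $\rho\A_+$ onto $\{g\in\A:\bar g=-g\}$ which doubles norms. The map $F\mapsto\cT F-\overline{\cT F}$ takes values in the same space and differs from it by at most $2\|\cT-1\|$ in norm. So a Neumann series gives a unique $F\in1+\rho\A_+$ for which $\cT F$ is real. This proves (i).

In (ii) we can write $\gamma=(1+\lambda)\rho^2\gamma_1=\kappa\rho\gamma_1$ with $\gamma_1\in\E^2$. Let $F$ correspond to $\gamma_1$. Since $\kappa$ is real, so is $\rho\cT F$. Therefore
\[
2\|F\|=\|\rho F-\overline{\rho F}\|\le2\|\cT-1\|\,\|F\|,
\]
and $F=0$.
\end{proof}

\begin{proposition}\label{prop:forward}
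Let $\delta$ be sufficiently small and $w\in\D$. There exist $u=u[w]\in\Sch$ and a smooth function $G$ of $x$ with values in $\operatorname{diag}(1,1+\lambda)\,SL_2(\E)$, both depending smoothly on $w$, with the following properties.
\begin{enumerate}[(i)]
\item We have $G_x+GA=BG$ with $B=\left(\begin{smallmatrix}0&1\\u+\kappa^2&0\end{smallmatrix}\right)$. As $x\to+\infty$, $G$ tends to $\operatorname{diag}(1,1+\lambda)$, and its derivatives in $x$ and in parameters tend to zero.
\item The vector $G\varphi=(f,f_x)^T$ is real on $\T\setminus\{\pm i\}$. The function $e^{\kappa x}f$ tends to $1$ at $+\infty$. At $-\infty$ it has a limit which depends on $w$ only through $S(-\infty)\in\A$.
\item There is a real function $b$ with $\|b\|_{L^\infty}\le C\tn w$ and $b_x=O_2$ such that
\begin{equation}\label{near}
u=-2w_--b\,\del_xw_-+O_4 .
\end{equation}
Moreover, for some fixed $J$ and with $C$ depending only on a bound for $\|e_J\|_{L^\infty}$,
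\begin{equation}\label{nearprim}
\|\I(u+2w_-)\|_{L^\infty}\le C\big(\eps^2+\eps^4\|e_J\|_{L^2}^2\big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\gamma^0(1)=(1,b)$. By \eqref{Tbound} and Lemma \ref{lem:rh} we have $|b|+|b_x|\le C\tn w$ and $b_x=O_2$. For rows depending on $x$ define $\nabla\gamma=\gamma_x+\gamma A$. Since $(\gamma\varphi)_x=(\nabla\gamma)\varphi$, this operation preserves the reality of $\gamma\varphi$. At $\lambda=1$ the matrix with rows $\gamma^0$ and $\nabla\gamma^0$ has determinant
\[
D=2+w_++b_x+b^2w_- ,
\]
which is close to $2$. We set
\[
h=\sqrt{2/D},\qquad \gamma=h\gamma^0,\qquad G=\begin{pmatrix}\gamma\\\nabla\gamma\end{pmatrix},
\]
so that $\det G=2$ at $\lambda=1$. The limits at $+\infty$ follow from those of $\cT$ and $w$.

The rows $\gamma$ and $\nabla\gamma$ are admissible. So is
\begin{equation}\label{second}
(\nabla^2-\kappa^2)\gamma=\gamma_{xx}+2\gamma_xA+\gamma A_x+\big((1-\lambda)w_+-(1+\lambda)w_--w_+w_-\big)\gamma ,
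\end{equation}
because $\kappa^2$ is real and the right-hand side lies in $(1+\lambda)\E^2$. There are unique real functions $u,u_1$ of $x$ such that \eqref{second} equals $u\gamma+u_1\nabla\gamma$ at $\lambda=1$. By Lemma \ref{lem:rh}(ii) this equality holds for all $\lambda$. Thus
\[
G_x+GA=\begin{pmatrix}0&1\\u+\kappa^2&u_1\end{pmatrix}G,\qquad(\det G)_x=u_1\det G .
\]
Evaluating at $\lambda=1$ gives $u_1=0$. Hence $\det G$ equals its limit $1+\lambda$ at $+\infty$, which proves (i).

For (ii), note that $e^{\kappa x}f=he^{\Real S}\cT F^0$, where $F^0$ corresponds to $\gamma^0$. As $x\to-\infty$ we have $h\to1$, and $\cT$ converges to an operator determined by $S(-\infty)$.

Finally, let $\ell=h_x/h=-D_x/(2D)$. The formula for $D$ shows that $\ell=O_3$. The first entry of \eqref{second} at $\lambda=1$, divided by $h$, reads
\begin{align*}
u+2w_-&=\ell_x+\ell^2-2(b_x+b\ell)w_--b\,\del_xw_--w_+w_-\\
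&=(\ell-bw_-)_x+\ell^2-(b_x+2b\ell+w_+)w_- .
\end{align*}
The first line gives \eqref{near}, and shows that $u\in\Sch$ depends smoothly on $w$. The second line gives \eqref{nearprim}.
\end{proof}

We can now define
\begin{equation}\label{defM}
\M(w)=(u_+,u_-)=\big(u[\widetilde w],\,u[w]\big).
\end{equation}
Let $\rho\in\T$ with $\Real\rho>0$, so that $\kappa\ge1$. Then $f(\rho)$ and $f(-\rho)$ solve $f_{xx}=(u+\kappa^2)f$. They decay at $+\infty$ and $-\infty$ respectively, and their Wronskian is $\det(G\Phi)=2\kappa$. It follows that $-\del_x^2+u>-1$ and
\begin{equation}\label{Gamma}
\Gamma(\kappa;u)=f(\rho)f(-\rho),\qquad \mathsf a(i\kappa;u)=\lim_{x\to-\infty}e^{\kappa x}f(x,\rho).
\end{equation}
Here $\mathsf a(k;u)$ is the transmission coefficient in the convention of \cite{W}, that is, the reciprocal of the transmission amplitude. It is holomorphic for $\Imag k>0$.

\subsection{From two Schr\"odinger operators to the Dirac operator}

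\begin{proposition}\label{prop:inverse}
The map $\M$ is injective. For suitable $k_0$ and $\delta'$ its range contains $\D'$, and $\M^{-1}$ is smooth there. Moreover $\M^{-1}(u)=O_2$, where the envelopes are now formed from $u$.
\end{proposition}

\begin{proof}
\textbf{Injectivity.} Suppose that $\M(w)=\M(w^*)$. The function $f$ is determined by $u$, since it is the only solution with $e^{\kappa x}f$ bounded and tending to $1$ at $+\infty$. Hence $G\Phi=G^*\Phi^*$, where the star marks objects built from $w^*$. So $P=\Phi^*\Phi^{-1}=(G^*)^{-1}G$ has entries in $\A_+$. By \eqref{mtilde}, the same argument for $\widetilde w$ shows that $\bar P$ has entries in $\A_+$. Therefore $P$ is a real matrix independent of $\rho$, with $\det P=1$.

The coefficient of $\lambda$ in $P_x+PA=A^*P$ shows that $P$ commutes with $\J$, so $P$ is a rotation. Taking symmetric parts in $A^*=P_xP^{-1}+PAP^{-1}$ gives $a^*\sigma_1=aP\sigma_1P^{-1}$. As $a,a^*>0$, we find $P=\pm1$ and $w=w^*$.

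\textbf{Two finite-dimensional spaces.} Let $u\in\D'$ and $d=\|u\|_{H^{k_0}}+\|\I u\|_{L^\infty}$. The proof of Lemma \ref{lem:riccati} applies without change when $w_+=0$ and $\rho^{-1}w_-$ is replaced by $-\eta u_\pm$. It yields solutions $y_\pm=O_2$ of $\eta y_x=2y+\eta y^2-\eta u_\pm$, which are real on $\T$. By \eqref{sigma} they satisfy $\|\I y_\pm\|\le Cd$. The real functions $f_\pm=\exp(-\kappa x+\I y_\pm)$ solve $f_{xx}=(u_\pm+\kappa^2)f$. Put
\[
\psi_\pm=\Big(f_\pm,\frac{\del_xf_\pm}{1+\lambda}\Big)^T,\qquad \cT_\pm F=e^{\I y_\pm}(F+\eta y_\pm F^o).
\]
As in \eqref{T} we have $\gamma\psi_\pm=e^{-\kappa x}\cT_\pm F$. The operators $\cT_\pm$ commute with multiplication by $\rho^2$, and
\[
\|\cT_\pm-1\|\le Cd,\qquad \del_x\cT_\pm=O_2,\qquad \cT_\pm(+\infty)=1 .
\]
The vector $\psi_\pm$ solves a first-order system with coefficients in $(1+\lambda)\E$, and $\eta(1+\lambda)=\rho^{-1}$. Hence for every smooth $\A_+$-valued function $F$ of $x$,
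\begin{equation}\label{raise}
(\eta\del_x-1)\cT_\pm F=\eta e^{\kappa x}\del_x(\gamma\psi_\pm)\in\rho^{-1}\cT_\pm\A_+ .
\end{equation}

Call a function of $x$ \emph{tame} if it is an analytic function of $(\cT_+,\cT_-)$ and their first three $x$-derivatives, defined near the values for $u=0$. If $k_0$ is large and $\delta'$ is small, a tame function is within $Cd$ of its value for $u=0$. It tends to this value at $+\infty$, and its derivative is $O_2$.

For $j=0,1$ consider
\[
Z_j=\rho^{-j}\cT_-\A_+\;\cap\;\rho^{1+j}\,\overline{\cT_+\A_+}\,.
\]
The operator
\[
\A_+\times\A_+\to\A\times\R^{2j+2},\qquad(F,H)\mapsto\big(\rho^{-j}\cT_-F-\rho^{1+j}\overline{\cT_+H},\;F_0,\dots,F_{2j+1}\big)
\]
is invertible when $\cT_\pm=1$, as one sees by comparing Fourier coefficients. It therefore remains invertible for small $d$. So $\dim Z_j=2j+2$, and $Z_0$ has a tame basis $\bn=(n_1,n_2)^T$ which equals $(1,-\rho)^T$ for $u=0$.

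\textbf{The Dirac system.} The four functions $\rho^{\pm1}n_i$ lie in $Z_1$. They are close to $\rho^{-1},\rho,-1,-\rho^2$, so they form a basis. By \eqref{raise} the functions $(\eta\del_x-1)n_i$ lie in $Z_1$ as well. Hence there are tame real $2\times2$ matrices $C_1,C_2$ with
\begin{equation}\label{nsystem}
\eta\bn_x-\bn=(\rho^{-1}C_1+\rho C_2)\bn .
\end{equation}
This says that $e^{-\kappa x}\bn$ solves the linear system with coefficient matrix $\lambda A_1+A_0$, where $A_1=C_1-C_2$ and $A_0=C_1+C_2$. For $u=0$ we have $A_1=\J$ and $A_0=\sigma_1$. At $\rho=i$, where $\eta=0$, \eqref{nsystem} becomes $A_1\bn=-i\bn$. Since $A_1$ is real, $A_1^2=-1$.

We apply three tame real gauge transformations, all close to the identity.
\begin{enumerate}[(a)]
\item The matrix $P_1=\frac12(1-\J A_1)$ satisfies $P_1A_1=\J P_1$, so it replaces $A_1$ by $\J$.
\item A rotation $P_2$ turns the symmetric traceless part of the new $A_0$ into $a\sigma_1$, with $a$ close to $1$. It commutes with $\J$, and $(P_2)_xP_2^{-1}$ is a multiple of $\J$.
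\item A scalar $P_3$ is chosen so that $\bm=P_3P_2P_1\bn$ satisfies $\det(\bm|_{\rho=1}\,|\,\bm|_{\rho=-1})=2$. By Liouville's formula at $\lambda=0$, the coefficient matrix is then traceless.
\end{enumerate}
Thus $e^{-\kappa x}\bm$ solves \eqref{dirac} for some smooth real $w$. Multiplying the two equations of this system gives
\[
a^2-\Big(\lambda+\frac v2\Big)^2=\Big(\frac{\del_xm_1}{m_1}-\kappa\Big)\Big(\frac{\del_xm_2}{m_2}-\kappa\Big).
\]
At $\rho=e^{i\pi/4}$, where $\lambda=-i$, this reads $a^2-1+iv-\frac14v^2=O_2$. Therefore $w=O_2$. In particular $w\in\Sch^2$, and $w$ depends smoothly on $u$. Taking $\eps=1$ we get $\|w\|_{H^2}\le Cd$, provided $k_0$ is large.

The vector $\bm$ is bounded and tends to $(1,-\rho)^T$ at $+\infty$, so it is the one in \eqref{jost}. Then $S=\log m_1$ has norm at most $Cd$, and \eqref{Sbound} gives $\|\theta\|_{L^\infty}\le Cd$. So $w\in\D$ if $\delta'$ is small.

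\textbf{Identification of $\M(w)$.} The entries of $\bm$ lie in $\cT_-\A_+$ and are close to $1$ and $-\rho$. Hence $\varphi=P\psi_-$ with $P\in\E^{2\times2}$ close to the identity. The first row of $P^{-1}$ maps $\varphi$ to the real function $f_-$, so it is admissible. By Lemma \ref{lem:rh}(i) we have $f_-=g(x)f$ with $g>0$ independent of $\rho$, where $f$ is the function from Proposition \ref{prop:forward}. Both pairs $f_-(\pm\rho)$ and $f(\pm\rho)$ have Wronskian $2\kappa$. So $g=1$ and $u[w]=u_-$.

By \eqref{mtilde} the entries of $\bm[\widetilde w]$ lie in $\cT_+\A_+$. The same argument gives $u[\widetilde w]=u_+$.
\end{proof}

\section{Approximation of solutions to the NLS hierarchy for all time}

\subsection{Proof of Theorem \ref{thm:1}}

\begin{lemma}\label{lem:green}
Let $s,l\in\N$ and $U\in\Sch$. There exist $\mu_0,C>0$, depending only on $s$, $l$, and a bound for $\|U\|_{H^{s+2l+2}}$, such that $\|\cR_l(\mu;U)\|_{H^{s+1}}\le C\mu^{-2l-2}$ for $\mu\ge\mu_0$.
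\end{lemma}

\begin{proof}
The solutions decaying at $\pm\infty$ have logarithmic derivatives $\mp(\mu+y_\pm)$, where $y_\pm=(2\mu\mp\del_X)^{-1}(U-y_\pm^2)$. For large $\mu$ this equation is solved by contraction in $H^{s+2l+2}$, with $y_\pm=O(\mu^{-1})$. Insert the identity $y_\pm=(U-y_\pm^2\pm\del_Xy_\pm)/(2\mu)$ into itself. Each step gains a power of $\mu$ and costs one derivative. After $2l+1$ steps, $y_\pm$ is a polynomial in $\mu^{-1}$ plus $O(\mu^{-2l-2})$ in $H^{s+1}$. Since $\Gamma=\big(1+\frac{y_++y_-}{2\mu}\big)^{-1}$ and $H^{s+1}$ is an algebra, the same holds for $\Gamma-1$. By uniqueness of asymptotic expansions the coefficients are the $\Gamma_j$.
\end{proof}

\begin{proposition}\label{prop:flow}
Let $w(t)$ be a smooth curve in $\D$ which satisfies \eqref{zc}, with $V=p(\lambda)A$ at $w=0$ for a real polynomial $p$. Let $u=u[w]$, and expand $p=\sum_j\pi_j\kappa^{2j}$ near $\lambda=1$. Then $\mathsf a(\cdot\,;u)$ does not depend on $t$, and whenever $2n+2>\deg p$ we have
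\begin{equation}\label{flow}
u_t=\sum_{j=0}^n\pi_j(-4)^{-j}K_j(u)+\frac4\pi\int_1^\infty\mu\,\Imag p\big(i\sqrt{\mu^2-1}\big)\,\del_x\cR_{n+1}(\mu;u)\dd\mu .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Evolution of the Jost solutions.} By \eqref{zc} the function $\varphi_t-V\varphi$ solves \eqref{dirac}. It is $O(e^{-\kappa x})$, so it is a multiple of $\varphi$. Letting $x\to+\infty$ identifies the factor:
\begin{equation}\label{phit}
\varphi_t=(V+\kappa p)\varphi,\qquad \Phi_t=V\Phi+\kappa p\,\Phi\sigma_3 .
\end{equation}
As $x\to-\infty$ we have $(V+\kappa p)\bm\to0$. Hence $S(-\infty)$ is constant in time. By Proposition \ref{prop:forward}(ii), \eqref{Gamma}, and analyticity, so is $\mathsf a(\cdot\,;u)$.

\textbf{The transformed Lax pair.} Let $\widehat V=(G_t+GV)G^{-1}$ and $c=\widehat V_{12}$. The matrix $\widehat V$ is traceless because $\det G=1+\lambda$, and it satisfies $B_t-\widehat V_x+[B,\widehat V]=0$. The first row of this equation gives $\widehat V_{11}=-\frac12c_x$ and $\widehat V_{21}=(u+\kappa^2)c-\frac12c_{xx}$. The lower left entry then becomes
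\begin{equation}\label{ut}
u_t=\cL c+2\kappa^2c_x\qquad\text{for }\Real\lambda>0 .
\end{equation}
As a function of $\lambda$, $c$ is holomorphic in this half-plane and real on the real axis. It is continuous and polynomially bounded on the closed half-plane. As $x\to+\infty$ it tends to $p$, locally uniformly in $\lambda$.

On the imaginary axis the matrix $\Psi=G\Phi$ is real, and $\Psi_t=\widehat V\Psi+\kappa p\Psi\sigma_3$ by \eqref{phit}. So $\Imag\widehat V=-\kappa\,(\Imag p)\,\Psi\sigma_3\Psi^{-1}$. Since $\det\Psi=2\kappa$, the upper right entry and \eqref{Gamma} give
\begin{equation}\label{jump}
\Imag c=(\Imag p)\,\Gamma(\mu;u)\qquad\text{at }\lambda=i\sqrt{\mu^2-1},\quad\mu\ge1 .
\end{equation}

\textbf{Recovering $c$.} Expand $c=\sum_jc_j\kappa^{2j}$ near $\lambda=1$. Then \eqref{ut} and the limit at $+\infty$ mean that
\begin{equation}\label{rec}
u_t=\cL c_0,\qquad \del_xc_j=-\tfrac12\cL c_{j+1},\qquad c_j(+\infty)=\pi_j .
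\end{equation}
Cauchy's formula reads $c_j=\frac1{2\pi i}\oint c\,(1-\lambda^2)^{-j-1}(-2\lambda)\dd\lambda$, with a small circle around $\lambda=1$. For large $j$ we may move the contour to the imaginary axis. The same applies to $p$ as soon as $2j>\deg p$. Using \eqref{jump} we obtain
\begin{equation}\label{cauchy}
c_j=\int_1^\infty\frac{\Gamma(\mu;u)}{\mu^{2j+2}}\dd\Omega,\qquad \pi_j=\int_1^\infty\frac{\dd\Omega}{\mu^{2j+2}},\qquad
\dd\Omega=-\frac2\pi\,\mu\Imag p\big(i\sqrt{\mu^2-1}\big)\dd\mu .
\end{equation}
Fix a large $n$. With $\cR_{-1}=\Gamma$, we claim that
\[
c_j=\sum_{i=0}^{n-j}\pi_{j+i}\Gamma_i+\int_1^\infty\frac{\cR_{n-j}(\mu;u)}{\mu^{2j+2}}\dd\Omega\qquad(0\le j\le n+1).
\]
By Lemma \ref{lem:green} and the continuity of $\Gamma$ in $\mu\ge1$, the integrals converge together with all their $x$-derivatives. For $j=n+1$ the claim is \eqref{cauchy}. From \eqref{lenard} we have
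\[
-\tfrac12\cL\Gamma_i=\del_x\Gamma_{i+1},\qquad -\tfrac12\cL\cR_l=\mu^2\del_x\cR_{l+1}.
\]
So the right-hand sides of the claim satisfy the recursion in \eqref{rec}. For $j\le n$ they also tend to $\pi_j$ at $+\infty$. The claim follows by downward induction on $j$.

Applying $\cL$ to $c_0$ now gives \eqref{flow} for large $n$. By the formula for $\pi_{n+1}$ in \eqref{cauchy}, the right-hand side of \eqref{flow} is the same for $n$ and $n+1$ whenever $2n+2>\deg p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We define $\M$ by \eqref{defM}. Everything except (ii) was shown in Propositions \ref{prop:forward} and \ref{prop:inverse} and in the paragraph between them. For (ii) we apply Proposition \ref{prop:flow} to $w$ with the polynomials \eqref{p}, and to $\widetilde w$ with the same polynomials evaluated at $-\lambda$.

The polynomial $p_{2m+1}$ is even, hence real on the imaginary axis. So \eqref{flow} reduces to $\del_tu_\pm=K_m(u_\pm)$, which rescales to the first equation in \eqref{eff}.

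The polynomial $p_{2m+2}$ is odd, and $\pi_{m+j}(-4)^{-m-j}=2\binom{1/2}j4^{-j}$. We rescale \eqref{flow} by \eqref{scaling}, using
\[
\Gamma(\sqrt2\eps\mu;u)(x)=\Gamma(\mu;U)(X),\qquad K_j(u)=2\eps^2(\sqrt2\eps)^{2j+1}K_j(U).
\]
For every $n\ge0$ this gives
\begin{equation}\label{even}
\mp\del_{T_{2m+2}}U_\pm=\sum_{j=0}^n\omega_jK_{m+j}(U_\pm)+\frac4\pi\int_{\frac1{\sqrt2\eps}}^\infty\mu\,(-4\mu^2)^m\sqrt{2\eps^2\mu^2-1}\;\del_X\cR_{m+n+1}(\mu;U_\pm)\dd\mu .
\end{equation}
The case $n=0$ is the second equation in \eqref{eff}.
\end{proof}

\subsection{Bounds that are uniform in time}

We take global existence and the Sobolev bounds from the work of X.~Liao and R.~Wegner.

\begin{proposition}[{\cite[Theorem 1.2]{LW} and \cite[Proposition 1.11]{W}}]\label{prop:wp}
Let $w^0\in\Sch^2$ be small in $H^1$.
\begin{enumerate}[(i)]
\item The equations \eqref{GPn}, $1\le n\le N$, have a common solution $w\in C^\infty(\R^N;\Sch^2)$ with initial value $w^0$. A smooth $\Sch^2$-valued solution of a single flow through $w^0$ is locally unique.
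\item For $h\ge1$ and $R>0$ there are $\eps_0,C>0$ such that $\eps<\eps_0$ and $\|W(\mathbf0)\|_{H^{h+1}}\le R$ imply $\sup_{\bT}\|W(\bT)\|_{H^h}\le C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y_k$ be the space of $g$ with $\langle x\rangle^kg\in H^s$ for all $s$. The references give these statements with $w\in C(\R^N;Y_1)$, so only the decay has to be improved.

Writing $V=p_nA+V'$ and linearizing \eqref{zc} at $w=0$ gives
\[
(\del_t-p_n\del_x)(2\lambda a-v)=(\del_x^2+4\lambda^2-4)V'_{11}.
\]
On the Fourier side the linear part of the flow is therefore diagonalized by $2\lambda(a-1)-v$ with $\lambda=\pm\sqrt{1+\xi^2/4}$, and its eigenvalues are $i\xi p_n(\lambda)$. Hence its group acts continuously on each $Y_k$. The nonlinear part vanishes to second order at $w=0$, so it maps $Y_k$ to $Y_{2k}$. Duhamel's formula, applied in one time variable after another, improves $w\in C(\R^N;Y_k)$ to $w\in C(\R^N;Y_{2k})$. Thus $w$ is continuous with values in $\Sch^2$, and it is smooth by the equations.
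\end{proof}

Sobolev norms do not control $\theta$, and dispersion prevents us from using the $L^1$ norm at later times. The next lemma fills this gap.

\begin{lemma}[Isospectral bound for the primitive]\label{lem:primitive}
If $U,U^0\in\Sch$ have the same transmission coefficient $\mathsf a$, then
\[
\|\I U\|_{L^\infty}\le C\big(1+\|U^0\|_{L^1}+\|U^0\|_{L^2}\big)
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
We use standard facts of scattering theory \cite{DT}. Let $f_1\sim e^{ikX}$ at $+\infty$ and $f_2\sim e^{-ikX}$ at $-\infty$ be the Jost solutions for $U$. For real $k\ne0$ we have $f_2/\mathsf a=\bar f_1+\mathsf rf_1$, where the reflection coefficient satisfies $|\mathsf r|^2=1-|\mathsf a|^{-2}$. The quantity
\[
\Lambda=\frac1\pi\int_\R\log\frac1{1-|\mathsf r(k)|}\dd k
\]
depends only on $\mathsf a$, and so does $\int_\R U$.

\textbf{Bound for $\Lambda$.} Let $-\kappa_j^2$ be the eigenvalues of $-\del_X^2+U^0$. The first trace formula \cite{ZF} and the sharp Lieb--Thirring inequality \cite{HLT} state that
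\[
\frac2\pi\int_\R\log|\mathsf a|\dd k=\int_\R U^0+4\sum_j\kappa_j,\qquad \sum_j\kappa_j\le\frac12\int_\R\max\{-U^0,0\}.
\]
Since $\log\frac1{1-|\mathsf r|}\le2\log|\mathsf a|+|\mathsf r|$, we get $\Lambda\le\|U^0\|_{L^1}+\frac1\pi\|\mathsf r\|_{L^1}$. For $|k|\ge1+\|U^0\|_{L^1}$ the Volterra equation for the Jost solutions of $U^0$ gives
\[
|\mathsf r(k)|\le C\,\frac{|\widehat{U^0}(2k)|}{|k|}+C\,\frac{\|U^0\|_{L^1}^2}{k^2},
\]
and elsewhere $|\mathsf r|\le1$. By Cauchy--Schwarz, $\Lambda\le C(1+\|U^0\|_{L^1}+\|U^0\|_{L^2})$.

\textbf{Bound for $\I U$.} Fix $X$ and set
\[
\varrho(k)=\Real\frac{f_1f_2}{\mathsf a}=|f_1|^2+\Real(\mathsf rf_1^2)\ge(1-|\mathsf r|)\,|f_1|^2 .
\]
The inequality $\log y\le y-1$ implies
\begin{equation}\label{log}
\log|f_1|^2\le\varrho-1+\log\frac1{1-|\mathsf r|}.
\end{equation}
Let $\Pi_\mu(k)=\frac{\mu}{\pi(k^2+\mu^2)}$ be the Poisson kernel. In the spectral representation of $\Gamma(\mu;U)(X)$ the continuous spectrum contributes $\int_\R\Pi_\mu\varrho\dd k$. For large $\mu$ the eigenvalues contribute nonnegative terms. Hence
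\[
\int_\R\Pi_\mu\,(\varrho-1)\dd k\le\Gamma(\mu;U)(X)-1=O(\mu^{-2}).
\]
The function $\chi(k)=e^{-ikX}f_1(X,k)$ is bounded and holomorphic in the upper half-plane, and $\chi(i\mu)=1+\frac1{2\mu}\I U(X)+O(\mu^{-2})$. By subharmonicity and \eqref{log},
\[
\frac{\I U(X)}\mu+O(\mu^{-2})=\log|\chi(i\mu)|^2\le\int_\R\Pi_\mu\log|f_1|^2\dd k\le\frac\Lambda\mu+O(\mu^{-2}).
\]
Letting $\mu\to\infty$ gives $\int_X^\infty U\le\Lambda$. Reflecting $U$ does not change $\mathsf a$, so also $\int_{-\infty}^XU\le\Lambda$. Therefore $\int_\R U^0-\Lambda\le\I U\le\Lambda$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:2} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We may assume $s\ge k_0$. Fix $J\ge2$ large enough for \eqref{nearprim} and for $s$ derivatives of \eqref{near}, and let $r\ge J+3$. Below, $C$ does not depend on $\eps$ or $\bT$. By Proposition \ref{prop:wp}, $W(\bT)$ is bounded in $H^{J+1}$. With \eqref{envelope} this gives, at all times,
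\begin{equation}\label{apriori}
\|e_J\|_{L^\infty}\le C,\qquad\|e_J\|_{L^2}^2\le C\eps^{-1},\qquad\|w\|_{H^2}\le C\eps^{3/2}.
\end{equation}

\textbf{The solution stays in $\D$.} At $\bT=\mathbf0$ we also have $\|e_J\|_{L^1}\le C\eps^{-1}$ and $\|\theta\|_{L^\infty}\le C\eps$. So $w(\mathbf 0)\in\D$ for small $\eps$. By \eqref{near} we have $u_\pm=O_2$, and therefore $\|U_\pm(\mathbf0)\|_{L^1\cap L^2}\le C$.

Consider a segment starting at $\mathbf0$ along which $w\in\D$. On it the transmission coefficients of $U_\pm$ are constant, by Proposition \ref{prop:flow}. Lemma \ref{lem:primitive} gives $\|\I U_\pm\|_{L^\infty}\le C$, that is, $\|\I u_\pm\|_{L^\infty}\le C\eps$. By \eqref{nearprim} for $w$ and $\widetilde w$, and by \eqref{apriori},
\[
\|\I(u_\pm\mp2w_\pm)\|_{L^\infty}\le C\eps^2 .
\]
Hence $\tn w\le C\eps$ on the segment. We choose $\eps_0$ with $C\eps_0<\delta/2$. Since $\tn w$ is continuous in $\bT$, it cannot reach $\delta$. Thus $w\in\D$ and $\tn w\le C\eps$ on all of $\R^N$, and $U_\pm$ solve \eqref{eff} by Theorem \ref{thm:1}.

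\textbf{The error estimate.} We now know that $|b|\le C\eps$, and also $b_x=O_2$. So the term $b\,\del_xw_-$ in \eqref{near} obeys the bounds of the class $O_4$. The same holds for $\widetilde w$. We obtain
\[
|\del_x^j(u_\pm\mp2w_\pm)|\le C\eps^{4+j}e_J\qquad(0\le j\le s).
\]
Dividing by $2\eps^2$, passing to the variable $X$, and using \eqref{apriori} proves \eqref{main}.

\textbf{Uniqueness.} The bounds above show that $u(\bT)\in\D'$ for all $\bT$ if $\eps_0$ is small. It suffices to treat one flow at a time. Let $u^*(t)$ be a smooth curve in $\D'$ which, after rescaling, solves the equations for $\del_{T_n}$ in \eqref{eff}. We claim that $w^*=\M^{-1}(u^*)$ solves \eqref{GPn}.

Fix $t_1$, and let $w^\circ$ be the solution of \eqref{GPn} with $w^\circ(t_1)=w^*(t_1)$. By Theorem \ref{thm:1} the curves $u^*$ and $\M(w^\circ)$ agree to first order at $t_1$. So $u^*=\M(w^\circ)+(t-t_1)^2g(t)$ with a smooth $\Sch^2$-valued $g$. Since $\M^{-1}$ is smooth, $w^*$ and $w^\circ$ also agree to first order at $t_1$. This proves the claim.

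By Proposition \ref{prop:wp}(i), the set of times at which another solution of \eqref{eff} agrees with $U$ is therefore open. It is also closed, so $U$ is unique. As the equations are uncoupled, the same is true for $U_+$ and $U_-$ separately.

\textbf{The converse.} Let $r_0$ be the exponent just used, and let $\|U^0\|_{r,1}\le R$ with a larger $r$. Then $u^0(x)=2\eps^2U^0(X)$ satisfies $\|u^0\|_{H^{k_0}}+\|\I u^0\|_{L^\infty}\le C\eps$, so $u^0\in\D'$. By Proposition \ref{prop:inverse} we have $w^0=\M^{-1}(u^0)=O_2$. If $r$ is large enough, \eqref{envelope} with $p=1$ gives $\|W^0\|_{r_0,1}\le C$. Part (i) applied to $W^0$ proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We apply Theorem \ref{thm:2} with $N+2n$ flows and with a Sobolev index so large that Lemma \ref{lem:green} holds uniformly in $\bT$ for all the remainders $\cR_{m+n+1}(\mu;U_\pm(\bT))$ with $2m+2\le N$. For small $\eps$, \eqref{even} then gives at all times
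\begin{equation}\label{remainder}
\Big\|K_m^\eps(U_\pm)-\sum_{j=0}^n\omega_jK_{m+j}(U_\pm)\Big\|_{H^s}\le C\eps\int_{\frac1{\sqrt2\eps}}^\infty\mu^{-2n-2}\dd\mu\le C\eps^{2n+2}.
\end{equation}
Let $\bT^\pm$ be the time vector with entries $T^\pm_{2l+1}=\tau_l^\pm$ and $T^\pm_{2l+2}=0$. Restricted to the odd times, $U_\pm$ solves the KdV hierarchy, so $U_\pm(\bT^\pm)=\mathcal U_\pm(\tau^\pm)$. Parametrize the segment from $\bT^\pm$ to $\bT$ by $[0,1]$. By \eqref{eff} the derivative of $U_\pm$ along it is
\[
\mp\sum_mT_{2m+2}\Big(K_m^\eps-\sum_{j=0}^n\omega_jK_{m+j}\Big)(U_\pm).
\]
We integrate this, use \eqref{remainder}, and add \eqref{main}.
\end{proof}

\end{document}
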